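# Width-Independent Packing and Robust PCA for Every Monotone Norm

Claude

*Autonomous unpublished manuscript*

**Abstract.** Given positive semidefinite $d\times d$ matrices $A_1,\dots,A_n$, a packing program asks for the convex combination of smallest norm. Width-independent solvers have so far been designed one family of norms at a time. We give one for *every* norm that is monotone in the Loewner order. It is deterministic, and it returns $(1+\epsilon)$-approximate primal and dual solutions after $\widetilde O(\epsilon^{-1})$ applications of the constraint map and its adjoint. For deterministic algorithms this is optimal up to logarithms, even for packing linear programs. Between applications, the solver maximizes a concave function over the dual ball of the norm. We also obtain polylogarithmic-depth solvers for all unitarily invariant norms, with nearly-linear work when the $A_i$ are diagonal. Finally, we show that robust sub-Gaussian PCA with respect to any monotone norm can be solved to error $O(\epsilon\log\epsilon^{-1})$ in $\widetilde O(\epsilon^{-1})$ passes over a sample of size linear in $d$.

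## 1 Introduction

Jambulapati, Li and Tian [JLT20] gave a width-independent solver for packing under Schatten norms, and used it for robust principal component analysis (PCA). Their work suggests asking which objectives admit such a solver. We show that monotonicity is the only property needed. Call a norm $N$ on positive semidefinite matrices *monotone* if $M\preceq M'$ implies $N(M)\le N(M')$.

**Problem 1: Packing under a monotone norm.** Every monotone norm can be written as $N(M)=\max_{Y\in\mathcal W}\langle M,Y\rangle$ for a convex set $\mathcal W$ of positive semidefinite matrices, its *dual ball*. Given $A_1,\dots,A_n\succeq0$, let
$$\mathcal A(x):=\sum_i x_iA_i,\qquad \mathcal A^*(Y):=(\langle A_i,Y\rangle)_{i\in[n]}.$$
By the minimax theorem, $\min_{x\in\Delta^n}N(\mathcal A(x))=\max_{Y\in\mathcal W}\min_i\langle A_i,Y\rangle$, where $\Delta^n$ is the simplex. The task is to find $x\in\Delta^n$ and $Y\in\mathcal W$ with
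$$N(\mathcal A(x))\le(1+\epsilon)\min_{i\in[n]}\langle A_i,Y\rangle. \tag{1}$$
A *query* is one evaluation of $\mathcal A$ or $\mathcal A^*$. A solver is *width-independent* if its number of queries is polylogarithmic in $n$ and $d$, regardless of the sizes of the $A_i$.

The operator norm gives the usual packing semidefinite program (SDP), and diagonal $A_i$ give packing linear programs. Other choices give Schatten and Ky Fan packing, box or polymatroid side constraints, and norms that are themselves values of SDPs. In general, Problem 1 is linear optimization over the nonnegative $x$ for which $\mathcal A(x)$ lies in a given down-closed convex set.

**Problem 2: Robust PCA under a monotone norm.** We receive samples from a sub-Gaussian distribution with covariance $\Sigma$, of which an adversary has replaced an $\epsilon$ fraction. The task is to find $Y\in\mathcal W$ with $\langle\Sigma,Y\rangle\ge(1-\gamma)N(\Sigma)$. For the operator norm this is the problem of [JLT20]. The Ky Fan $k$-norm gives $k$-PCA, and other norms give relaxations of sparse or constrained PCA.

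### 1.1 Previous work

**Width-independent solvers.** The study of positive linear programs in parallel began with Luby and Nisan [LN93], and the iteration count stood at $\widetilde O(\epsilon^{-2})$ for a decade [AO15, MRWZ16]. Diakonikolas and Kornowski [DK26] recently improved this to $\widetilde O(\epsilon^{-1})$ and proved a nearly matching deterministic lower bound. Packing SDPs were solved in [JY11, PTZ16, ALO16], and the best published count we know of is $\widetilde O(\epsilon^{-2})$ [ALO16, JLT20].

Beyond the operator norm, solvers exist for $\ell_p$ norms [DFO20] and for Schatten-$p$ norms with $p$ odd [JLT20]. The Ky Fan $k$-norm was handled in [CMY20], with a polynomial dependence on $k$. These analyses use an explicit smooth potential, such as a softmax over $d$ eigenvalues. A general monotone norm may have exponentially many facets, and a softmax over them costs a factor polynomial in $d$.

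**General norms.** Chakrabarty and Swamy [CS19] reduce symmetric norms to a few top-$k$ norms, which we use in Section 3.3. Kesselheim, Molinaro and Singla [KMS24] approximate symmetric norms by norms with a supermodular power, for use in online algorithms. The property we need is different, and every monotone norm has it up to a factor $1+\epsilon$.

Constraint sampling [Cla95, Ass24] is another route to few *passes* over the input that is insensitive to $\mathcal W$. It reads $\mathrm{poly}(d)$ individual constraints per pass. It therefore makes polynomially many queries, and gives no saving when $n$ is comparable to $d$.

**Robust PCA.** The error $O(\epsilon\log\epsilon^{-1})$ for the top eigenvector is due to [JLT20]. It was achieved in nearly-linear time in [DKPP23] and extended to $k$-PCA in [JKL+24]. The entire covariance can be estimated in polynomial time [DHPT25], but with many more samples.

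### 1.2 Our results

**Packing.** Our main result is proved in Section 4.

**Theorem 1.** *For every monotone norm, a deterministic algorithm solves Problem 1 with $O(\epsilon^{-1}\log^6\frac{nd}{\epsilon})$ queries. Between queries, it performs vector and matrix arithmetic and approximately solves at most one convex problem over $\mathcal W$. That problem depends on the input only through at most two $d\times d$ matrices.*

By [DK26], any deterministic algorithm achieving (1) for diagonal $A_i$ and the operator norm needs $\Omega(\epsilon^{-1}\log\epsilon^{-1})$ queries, on instances of size $\mathrm{poly}(\epsilon^{-1})$. So Theorem 1 is tight up to logarithms, and no monotone norm is harder in this sense than $\ell_\infty$.

Some optimization over the norm is unavoidable: for $A_i=e_ie_i^\top$, Problem 1 is linear optimization over its unit ball. Our subproblems take polynomial time given a separation oracle for $\mathcal W$. We do not claim that they parallelize in general. For unitarily invariant norms, we can parallelize the whole computation.

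**Theorem 2.** *Let $N(M)=\varphi(\lambda(M))$, where $\lambda(M)$ is the spectrum and $\varphi$ is any symmetric norm, given by an evaluation oracle. Write $\Lambda=\mathrm{poly}(\log(nd),\epsilon^{-1})$.*

1. *Problem 1 can be solved in $\widetilde O(\epsilon^{-2})$ iterations. Each uses two queries, one eigendecomposition, $\Lambda$ evaluations of $\varphi$, and further polynomial work of depth $\Lambda$.*
2. *If the $A_i$ are diagonal with $\mathrm{nnz}$ nonzero entries in total, Problem 1 can be solved in depth $\Lambda$, with work $\widetilde O(\mathrm{nnz}/\epsilon)+d\Lambda$ and $\Lambda$ evaluations of $\varphi$.*

Part 1 includes the Ky Fan norms, with no dependence on $k$, and the Schatten norms for all real $p\ge1$.

**Robust PCA.** The dual solution of a suitable packing program solves Problem 2 (Section 5).

**Theorem 3.** *Under Assumption 2, let $\epsilon$ be sufficiently small and $n=\Omega\big(\frac{d+\log\delta^{-1}}{(\epsilon\log\epsilon^{-1})^2}\big)$. With probability $1-\delta$, the following holds for all monotone norms simultaneously. An algorithm making $\widetilde O(\epsilon^{-1})$ passes over the samples outputs $Y\in\mathcal W$ with*
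$$\langle\Sigma,Y\rangle\ge(1-O(\epsilon\log\epsilon^{-1}))\,N(\Sigma).$$

For the operator norm this recovers the statistical guarantee of [JLT20], and it is not faster than [DKPP23]. The new content is the generality of $N$.

**Techniques.** We replace $\langle A_i,Y\rangle$ by $\langle A_i,Y^\alpha\rangle$ for $\alpha$ slightly below 1. Once $\mathcal W$ is normalized, this barely changes the values. However, it makes each of the $n$ functions curved on its own scale, whatever the shape of $\mathcal W$. This already gives an $\widetilde O(\epsilon^{-2})$ solver.

For the optimal rate we start from the linear-log game and the relative entropy regularizer of [DK26]. They note that it is unclear how to compute proximal steps for that regularizer. They replace it by one built from couplings, which uses the fact that both players range over simplices. We instead put $Y^\alpha$ inside the regularizer. Proximal steps can then be computed by a linearly convergent scaling iteration, for any convex $\mathcal W$ and without commutativity.

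## 2 Preliminaries

**General notation.** Logarithms are natural, and $\widetilde O$ hides factors polylogarithmic in $nd/\epsilon$. Products (written $\circ$), quotients and powers of vectors are entrywise. For nonnegative vectors $r,s$, let
$$\mathrm{KL}(r\|s):=\sum_i\Big(r_i\log\frac{r_i}{s_i}-r_i+s_i\Big),\qquad \mathrm H(r,s):=\sum_i(\sqrt{r_i}-\sqrt{s_i})^2.$$
We use the standard bounds $\mathrm H(r,s)\le\mathrm{KL}(r\|s)\le\sum_i(r_i-s_i)^2/s_i$. Throughout, $\epsilon\le\frac14$. It suffices to prove (1) with $1+O(\epsilon)$ in place of $1+\epsilon$.

**Matrices.** We write $\langle M,Y\rangle=\mathrm{Tr}(MY)$, which is nonnegative for $M,Y\succeq0$.

**Fact 1** ([Bha97], Chapter V). *For $\alpha\in(0,1)$, the map $Y\mapsto Y^\alpha$ is operator concave on positive definite matrices, and*
$$Y^\alpha=\frac{\sin\pi\alpha}{\pi}\int_0^\infty t^{\alpha-1}\big(I-t(tI+Y)^{-1}\big)\,dt.$$

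**Monotone norms.** We take $\mathcal W$ to be a compact convex set of positive semidefinite matrices containing a positive definite one. Every monotone norm has such a dual ball, namely $\{Y\succeq0:\langle M,Y\rangle\le N(M)\text{ for all }M\succeq0\}$. To see that this set recovers $N$, extend $N$ to symmetric $S$ by $\inf\{N(M):M\succeq0,\ M\succeq S\}$. The extension is sublinear and monotone, so its subgradients are positive semidefinite.

**Assumption 1.** *For some $\kappa\ge e^2$, every $Y\in\mathcal W$ satisfies $I\preceq Y\preceq\kappa I$. Moreover $\min_i\mathrm{Tr}A_i=1$ and $\max_i\mathrm{Tr}A_i\le\kappa$. We write $L:=\log\kappa$.*

**Lemma 1.** *Using one query and losing a factor $1-\epsilon$, we can enforce Assumption 1 with $\kappa=2d/\epsilon$.*

*Proof.* Take $Y_0\in\mathcal W$ with $\mathrm{Tr}(Y_0^{-1}Y)\le2d$ for all $Y\in\mathcal W$. By first-order optimality, the maximizer of $\log\det$ over $\mathcal W$ satisfies this even with $d$ in place of $2d$. Then $Y\preceq2dY_0$ on $\mathcal W$.

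Replace $\mathcal W$ by its subset $(1-\epsilon)\mathcal W+\epsilon Y_0$, which lowers $N$ by at most a factor $1-\epsilon$. With $T=(\epsilon Y_0)^{1/2}$, substitute $T^{-1}YT^{-1}$ for $Y$ and $TA_iT$ for $A_i$. Inner products are unchanged, and now $I\preceq Y\preceq\kappa I$.

One query gives all the traces. If some trace is zero, the problem is trivial. Otherwise, rescale so that the smallest trace is 1, attained at $i_0$, and discard every $i$ with $\mathrm{Tr}A_i>\kappa$. A discarded index has $\langle A_i,Y\rangle>\kappa\ge\langle A_{i_0},Y\rangle$ for all $Y\in\mathcal W$, so it does not affect (1). ∎

**The subproblem.** Given an exponent $\alpha\in(0,1)$, define
$$a_i(Y):=\langle A_i,Y\rangle,\qquad k_i(Y):=\langle A_i,Y^\alpha\rangle.$$
Each of the vectors $a(Y)$, $k(Y)$ costs one query. Under Assumption 1, $1\le k_i\le a_i\le\kappa^2$ on $\mathcal W$.

For $\Theta,M\succeq0$, let $g(Y)=\langle\Theta,Y\rangle+\langle M,Y^\alpha\rangle$, which is concave by Fact 1. The routine $\mathsf{Best}(\Theta,M)$ returns $Y\in\mathcal W$ with
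$$\langle\nabla g(Y),Y'-Y\rangle\le\zeta\quad\text{for all }Y'\in\mathcal W. \tag{2}$$
In all our calls, $\zeta^{-1}$, $\|\Theta\|$ and $\|M\|$ are at most $\mathrm{poly}(nd/\epsilon)$. Since $Y\succeq I$, the Hessian of $g$ is then polynomially bounded on $\mathcal W$. Hence any maximizer to sufficiently small inverse-polynomial additive error satisfies (2). The ellipsoid method finds one, as well as $Y_0$, when $\mathcal W$ is well-bounded and has a separation oracle [GLS88].

**Distributions.** We use the corruption model of [JLT20], taking $\epsilon n$ to be an integer.

**Assumption 2.** *A mean-zero distribution on $\mathbb R^d$ has covariance $\Sigma$, and satisfies $\mathbb E\,e^{\langle v,X\rangle}\le e^{c\,v^\top\Sigma v/2}$ for all $v$ and a constant $c$. An adversary inspects $n$ independent samples and replaces $\epsilon n$ of them. The result is $X_1,\dots,X_n$, and $G$ denotes the set of untouched indices.*

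## 3 Smoothing a monotone norm

### 3.1 A smoothness inequality

Fix $p>1$, $\alpha=1-\frac1p$, and $\Theta\succeq0$. For $z\in\mathbb R^n_{>0}$, let
$$g_z(Y):=\langle\Theta,Y\rangle+\langle z,k(Y)\rangle,\qquad F(z):=\max_{Y\in\mathcal W}g_z(Y).$$
Suppose $\Theta=0$. If $\mathcal W$ were the set of trace-one positive semidefinite matrices, $F(z)$ would be exactly the Schatten-$p$ norm of $\mathcal A(z)$. The next lemma shows that for every $\mathcal W$, the function $F$ responds to multiplicative changes as a Schatten-$p$ norm does. The construction is in the spirit of Calderón's interpolation of lattices [Cal64].

**Lemma 2.** *Let $Y=\mathsf{Best}(\Theta,\mathcal A(z))$ and $q=z\circ k(Y)$. For every $\theta\in\mathbb R^n_{>0}$,*
$$F(z\circ\theta)\le g_z(Y)+\zeta+\frac1p\sum_iq_i(\theta_i^p-1).$$

*Proof.* Each $k_i$ is concave and homogeneous of degree $\alpha$, so $\langle\nabla k_i(Y),Y\rangle=\alpha k_i(Y)$. For $Y'\in\mathcal W$ and $s>0$, the tangent inequality at $Y$ gives
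$$s^\alpha k_i(Y')=k_i(sY')\le\tfrac1pk_i(Y)+s\langle\nabla k_i(Y),Y'\rangle.$$
Take $s=\theta_i^{-p}$ and multiply by $z_i\theta_i^p$. Summing over $i$ and adding $\langle\Theta,Y'\rangle$ yields
$$g_{z\circ\theta}(Y')\le\frac1p\sum_iq_i\theta_i^p+\langle\nabla g_z(Y),Y'\rangle.$$
By (2), the last term is at most $\langle\nabla g_z(Y),Y\rangle+\zeta=g_z(Y)-\frac1p\sum_iq_i+\zeta$. ∎

### 3.2 A multiplicative algorithm

Lemma 2 lets us run a classical multiplicative update from experimental design [STT78]. This update has been analyzed for various explicit objectives, including Schatten norms, in [Zha22, CL26].

**Algorithm 1:** $\mathsf{NormPacking}$

1. Set $p=L/\epsilon$, $\alpha=1-1/p$, $\zeta=\epsilon/p$, $T=\lceil p\log(n\kappa^2)/\epsilon\rceil$, and $x_0=\frac1n\mathbf 1$.
2. For $t=0,\dots,T$:
   - $Y_t\gets\mathsf{Best}(0,\mathcal A(x_t))$, $\ k_t\gets k(Y_t)$, $\ \nu_t\gets\langle x_t,k_t\rangle$.
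   - $x_{t+1}\gets x_t\circ k_t^{-1/(p-1)}/Z_t$, where $Z_t$ normalizes the sum to 1.
3. Return the $x_t$ with the smallest $\nu_t$, and $\bar Y=\frac1T\sum_{t<T}Y_t$.

**Proposition 1.** *Under Assumption 1, the output of Algorithm 1 satisfies (1) with factor $e^{4\epsilon}$.*

*Proof.* Let $\theta=x_{t+1}/x_t$ and $q=x_t\circ k_t$. Then $\sum_iq_i=\nu_t$ and $\sum_iq_i\theta_i^p=Z_t^{1-p}$. Apply Lemma 2 to $s\theta$, where $s^pZ_t^{1-p}=\nu_t$. Since $\Theta=0$, the function $F$ is homogeneous, so
$$s\nu_{t+1}\le sF(x_{t+1})\le\nu_t+\zeta\le e^\zeta\nu_t.$$
Therefore $\nu_{t+1}^p\le e^\epsilon\nu_t^{p-1}Z_t^{1-p}$. Substituting the update rule, for every $i$,
$$\log k_{t,i}\ge\log\nu_{t+1}-\epsilon+(p-1)\log\frac{\nu_{t+1}\,x_{t,i}}{\nu_t\,x_{t+1,i}}.$$
The last term telescopes over $t<T$ to at least $-p\log(n\kappa^2)\ge-\epsilon T$, because $\nu_t\in[1,\kappa^2]$. With $\nu=\min_t\nu_t$, the AM–GM inequality gives $a_i(\bar Y)\ge\frac1T\sum_{t<T}k_{t,i}\ge e^{-2\epsilon}\nu$.

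Finally, $Y\preceq e^\epsilon Y^\alpha$ on $\mathcal W$. So the returned $x$ has $N(\mathcal A(x))\le e^\epsilon F(x)\le e^\epsilon(\nu+\zeta)\le e^{2\epsilon}\nu$. ∎

### 3.3 Unitarily invariant norms

*Proof of Theorem 2.* Normalize $\varphi(e_1)=1$, and let $W$ be the set of $y\ge0$ with $\langle y,b\rangle\le\varphi(b)$ for all $b\ge0$. Following [CS19], let $j_1=1$ and $j_{l+1}=\min(d,\lfloor(1+\epsilon)j_l\rfloor+1)$, stopping at $j_m=d$. Then $m=O(\epsilon^{-1}\log 2d)$. Define
$$\mathcal C:=\Big\{c\in\mathbb R^m_{\ge0}:\sum_lc_l\mathbf 1_{[j_l]}\in W\Big\}.$$

*Reduction to Ky Fan norms.* Given a nonincreasing $y\in W$, average it over the blocks $(j_{l-1},j_l]$. The result lies in $W$ and has the form $\sum_lc_l\mathbf 1_{[j_l]}$ with $c\ge0$. Each of its prefix sums is at least $(1+\epsilon)^{-1}$ times that of $y$. Summation by parts gives
$$(1+\epsilon)^{-1}N(M)\le\max_{c\in\mathcal C}\sum_lc_l\|M\|_{(j_l)}\le N(M),$$
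where $\|M\|_{(j)}$ is the sum of the top $j$ eigenvalues.

Replace each $A_i$ by the direct sum of $m$ copies of itself, and use the convex dual ball
$$\mathcal W'=\Big\{\bigoplus_lc_lY_l:\ c\in\mathcal C,\ \ c_l\ge\tfrac{\epsilon}{md},\ \ \tfrac\epsilon dI\preceq Y_l\preceq I,\ \ \mathrm{Tr}\,Y_l\le j_l\Big\}.$$
Since $\frac1{md}\mathbf 1\in\mathcal C$, the two lower bounds cost a factor $(1-\epsilon)^2$. A dual solution maps back to $\sum_lc_lY_l$, which lies in the dual ball of $N$. All eigenvalues in $\mathcal W'$ lie in $[\epsilon^2/(md^2),1]$. After scaling, and discarding indices as in Lemma 1, Assumption 1 holds with $\kappa=\mathrm{poly}(d/\epsilon)$.

*Optimizing over $\mathcal C$.* Membership in $\mathcal C$ need only be tested against block-constant $b$, since averaging $b$ over blocks does not increase $\varphi(b)$. This is an $m$-dimensional convex problem. So concave functions can be maximized over $\mathcal C$, to inverse-polynomial accuracy, with $\Lambda$ operations and evaluations [GLS88].

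*Part 1.* Run Algorithm 1. The subproblem is to maximize $\sum_lc_l^\alpha\langle M,Y_l^\alpha\rangle$, so the $Y_l$ can be optimized separately from $c$. By von Neumann's trace inequality, we may take $Y_l$ diagonal in an eigenbasis of $M$. Its eigenvalues are $\tau_l\lambda_j(M)^p$ clipped to $[\epsilon/d,1]$, for a scalar $\tau_l$ found by bisection. We then optimize $c$.

*Part 2.* Restrict $\mathcal W'$ to diagonal matrices and run the algorithm of Theorem 1. The subproblem is to maximize $\sum_l\psi_l(c_l)$ over $c$. Here the concave function $\psi_l(c_l)$ is the maximum of a separable concave function of $d$ variables, subject to box constraints and one linear constraint. Bisection on the multiplier evaluates it with $\widetilde O(d)$ work and polylogarithmic depth. ∎

## 4 Packing with the optimal number of queries

Throughout this section, Assumption 1 holds and $\alpha=1-\frac1L$. This smoothing distorts values by a constant factor, so we use it only inside a regularizer.

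### 4.1 The potential

The algorithm maintains weights $\omega\in\mathbb R^n_{>0}$ and an unnormalized primal solution $X\in\mathbb R^n_{\ge0}$. For $P=(r,Y)\in\mathbb R^n_{\ge0}\times\mathcal W$, define
$$f_{\omega,X}(P):=\langle\mathcal A(X),Y\rangle+\sum_ir_i\Big(2+\log\frac{\omega_ik_i(Y)}{r_i^2}\Big).$$
For fixed $Y$, the best $r$ is $\sqrt{\omega\circ k(Y)}$. Our potential is
$$\Phi(\omega,X):=\max_Pf_{\omega,X}(P)=\max_{Y\in\mathcal W}\Big\{\langle\mathcal A(X),Y\rangle+2\sum_i\sqrt{\omega_ik_i(Y)}\Big\}. \tag{3}$$
We measure the distance from $P=(r,Y)$ to $P'=(r',Y')$ by
$$h(P',P):=\mathrm H(r',r)+\sum_ir_i\Big(\sqrt{a_i(Y')/a_i(Y)}-1\Big)^2.$$

We need two inequalities, both proved in Appendix A. The first says that the curvature of $k_i$ controls changes in $a_i$.

**Lemma 3.** *For $Y,Y'\in\mathcal W$ and every $i$,*
$$k_i(Y)+\langle\nabla k_i(Y),Y'-Y\rangle-k_i(Y')\ge\frac1{44L}\Big(\sqrt{a_i(Y')}-\sqrt{a_i(Y)}\Big)^2.$$

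The second is a relative Lipschitz condition in the sense of [CST21]. A related condition for the linear-log game appears in [DK26].

**Lemma 4.** *Let $P=(r,Y)$, $Q=(r',Y')$, $R=(r'',Y'')$, and write $a,a',a''$ for $a(Y),a(Y'),a(Y'')$. Then*
$$\sum_i\Big[(r_i''-r_i')\log\frac{a_i}{a_i'}+\Big(\frac{r_i'}{a_i'}-\frac{r_i}{a_i}\Big)(a_i''-a_i')\Big]\le8L\big(h(Q,P)+h(R,Q)\big).$$

### 4.2 Computing proximal steps

The following scaling iteration maximizes $f_{\omega,X}$ to high accuracy.

**Algorithm 2:** $\mathsf{Prox}(\omega,X)$

1. Set $\Theta=\mathcal A(X)$ and $z=\sqrt\omega$.
2. Repeat $J+1$ times:
   - $Y\gets\mathsf{Best}(\Theta,\mathcal A(z))$, $\ q\gets z\circ k(Y)$, $\ s\gets\omega/z$.
   - $z\gets z\circ(s/q)^{1/(L+1)}$.
3. Return the last pair $(q,Y)$.

**Proposition 2.** *Let $\delta\in(0,1)$ and $\|\omega\|_\infty\le8n^2\kappa^2$. Take $\zeta=\delta/(40\kappa^2L^2)$ and a suitable $J=O(L\log\frac{n\kappa}\delta)$. Then the output $P$ of Algorithm 2 satisfies*
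$$f_{\omega,X}(P')\le f_{\omega,X}(P)+\delta-\frac{h(P',P)}{44L}\qquad\text{for all }P'. \tag{4}$$

*Proof.* Write $f=f_{\omega,X}$ and $\Phi=\Phi(\omega,X)$, and use $g_z$ and $F$ from Section 3.1 with $p=L$. Expanding the definitions shows that for every $z>0$,
$$f(r',Y')=g_z(Y')+\|\omega/z\|_1-\mathrm{KL}\big(r'\,\|\,z\circ k(Y')\big)-\mathrm{KL}(r'\,\|\,\omega/z). \tag{5}$$
In particular, $\Delta(z):=F(z)+\|\omega/z\|_1-\Phi$ is nonnegative.

*Linear convergence.* Consider one iteration, with values $z,Y,q,s$ and next iterate $z^+$. Let $E=g_z(Y)+\|s\|_1-\Phi$, so that $E\le\Delta(z)$. Evaluating (3) at $Y$ gives $\Phi\ge\langle\Theta,Y\rangle+2\sum_i\sqrt{q_is_i}$. This says that $E\le\mathrm H(q,s)$.

Let $\beta=\frac1{L+1}$. Lemma 2 with $\theta=(s/q)^\beta$ gives
$$\Delta(z^+)\le E+\zeta-\Big(1+\frac1L\Big)\sum_i\Big(\beta q_i+(1-\beta)s_i-q_i^\beta s_i^{1-\beta}\Big).$$
By weighted AM–GM, $q_i^\beta s_i^{1-\beta}\le2\beta\sqrt{q_is_i}+(1-2\beta)s_i$. So the sum is at least $\beta\,\mathrm H(q,s)$, and
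$$0\le\Delta(z^+)\le E+\zeta-\tfrac1L\mathrm H(q,s).$$
Combining this with the two bounds on $E$,
$$\Delta(z^+)\le(1-\tfrac1L)\Delta(z)+\zeta,\qquad \mathrm H(q,s)\le L(\Delta(z)+\zeta).$$
Initially $\Delta\le2\kappa^2\|\sqrt\omega\|_1\le6n^2\kappa^3$. Hence, in the last iteration,
$$\mathrm H(q,s)\le6Ln^2\kappa^3e^{-J/L}+L(L+1)\zeta.$$

*From Hellinger distance to KL divergence.* The update replaces $z_i^2/\omega_i$ by a weighted geometric mean of itself and $1/k_i(Y)\le1$. So $z_i^2\le\omega_i$ throughout, and $q_i/s_i=z_i^2k_i(Y)/\omega_i\le\kappa^2$. It follows that
$$\mathrm{KL}(q\|s)\le\sum_i\frac{(q_i-s_i)^2}{s_i}\le4\kappa^2\,\mathrm H(q,s).$$
Our choices of $\zeta$ and $J$ therefore ensure $\zeta+2\,\mathrm{KL}(q\|s)\le\delta$.

*Proof of (4).* Let $z,Y,q,s$ be the values in the last iteration, before $z$ is updated. By (5),
$$f(P)=g_z(Y)+\|s\|_1-\mathrm{KL}(q\|s),\qquad f(P')\le g_z(Y')+\|s\|_1-\mathrm H(r',s).$$
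By (2), Lemma 3, and $z_ia_i(Y)\ge q_i$,
$$g_z(Y')\le g_z(Y)+\zeta-\frac1{44L}\sum_iq_i\Big(\sqrt{a_i(Y')/a_i(Y)}-1\Big)^2.$$
The triangle inequality for $\sqrt{\mathrm H}$ gives $\mathrm H(r',s)\ge\frac12\mathrm H(r',q)-\mathrm{KL}(q\|s)$. These bounds together give (4). ∎

### 4.3 Algorithm and analysis

We first solve a decision problem for a threshold $\lambda\in[1,\kappa]$. The outer loop is an extragradient method in dual form [Nem04, Nes07]. For $P=(r,Y)$, define
$$\mathsf{Step}(\omega,X;P):=\Big(\omega\circ\big(\lambda/a(Y)\big)^\eta,\ \ X+\eta\,r/a(Y)\Big).$$

**Algorithm 3:** $\mathsf{Decide}(\lambda)$

1. Set $\eta=\frac1{400L^2}$, $\ \Omega=(2n\kappa)^2$, $\ T=\lceil\frac{\log\Omega}{\eta\epsilon}\rceil$, $\ \delta=\frac1{2T}$, $\ \omega_0=\mathbf 1$, and $X_0=0$.
2. For $t=0,\dots,T-1$:
   - $P_t\gets\mathsf{Prox}(\omega_t,X_t)$.
   - $Q_t=(r_t,Y_t)\gets\mathsf{Prox}(\mathsf{Step}(\omega_t,X_t;P_t))$.
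   - $(\omega_{t+1},X_{t+1})\gets\mathsf{Step}(\omega_t,X_t;Q_t)$.
   - If $\|\omega_{t+1}\|_\infty\ge\Omega$, return $x=X_{t+1}/\|X_{t+1}\|_1$.
3. Return $\bar Y=\frac1T\sum_{t<T}Y_t$.

One step multiplies a weight by at most $\kappa^\eta\le2$. So every call to $\mathsf{Prox}$ has $\|\omega\|_\infty\le2\Omega$, and Proposition 2 applies.

**Lemma 5.** *In every iteration of Algorithm 3,*
$$\Phi(\omega_{t+1},X_{t+1})-\lambda\|X_{t+1}\|_1\le\Phi(\omega_t,X_t)-\lambda\|X_t\|_1+2\delta.$$

*Proof.* For $P=(r,Y)$ and $P'=(r',Y')$, let
$$B(P,P'):=\sum_i\Big(r_i'\log\frac{\lambda}{a_i(Y)}+r_i\frac{a_i(Y')}{a_i(Y)}\Big).$$
A step with $P$ adds exactly $\eta B(P,\cdot)$ to the function $f$. Write $P=P_t$ and $Q=Q_t$, and let $f$ and $f^+$ be the functions at times $t$ and $t+1$. Then $f^+=f+\eta B(Q,\cdot)$, and $Q$ was computed for the function $f+\eta B(P,\cdot)$.

Applying (4) once to $Q$ and once to $P$, we get for every $R$
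$$f(R)+\eta B(P,R)\le f(Q)+\eta B(P,Q)+\delta-\frac{h(R,Q)}{44L},\qquad f(Q)\le f(P)+\delta-\frac{h(Q,P)}{44L}.$$
Adding these inequalities,
$$\begin{aligned}f^+(R)\le{}&f(P)+2\delta+\eta B(Q,Q)-\frac{h(Q,P)+h(R,Q)}{44L}\\&+\eta\big[B(Q,R)-B(P,R)-B(Q,Q)+B(P,Q)\big].\end{aligned}$$
The bracket is the left side of Lemma 4, and $8L\eta\le\frac1{44L}$. So the last two terms sum to at most zero. Finally, $1+\log u\le u$ gives
$$\eta B(Q,Q)\le\eta\lambda\|r_t/a(Y_t)\|_1=\lambda(\|X_{t+1}\|_1-\|X_t\|_1).$$
Maximizing over $R$ proves the claim. ∎

**Proposition 3.** *Algorithm 3 returns either $x\in\Delta^n$ with $N(\mathcal A(x))\le\lambda$, or $\bar Y\in\mathcal W$ with $\min_ia_i(\bar Y)\ge e^{-\epsilon}\lambda$.*

*Proof.* Initially $\Phi\le2n\kappa$. Evaluate (3) at a maximizer of $\langle\mathcal A(X_t),Y\rangle$, and use $k_i\ge1$ and Lemma 5. This gives
$$N(\mathcal A(X_t))+2\sqrt{\|\omega_t\|_\infty}\le\Phi(\omega_t,X_t)\le2n\kappa+1+\lambda\|X_t\|_1.$$
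If $\|\omega_t\|_\infty\ge\Omega$, the second term on the left is at least $4n\kappa$. Then $N(\mathcal A(X_t))\le\lambda\|X_t\|_1$, as required.

Otherwise the loop runs to completion, and for every $i$,
$$\eta\sum_{t<T}\log\frac{\lambda}{a_i(Y_t)}=\log\omega_{T,i}<\log\Omega\le\eta\epsilon T.$$
By AM–GM, $a_i(\bar Y)\ge e^{-\epsilon}\lambda$. ∎

*Proof of Theorem 1.* Apply Lemma 1. We maintain numbers $\lambda_-\le\lambda_+$, a primal solution of value at most $\lambda_+$, and a dual solution of value at least $e^{-\epsilon}\lambda_-$. Initially $\lambda_-=1$, witnessed by any $Y\in\mathcal W$. Also $\lambda_+=\kappa$, witnessed by the vertex $e_{i_0}$ of smallest trace.

Each call to $\mathsf{Decide}(\sqrt{\lambda_-\lambda_+})$ halves $\log(\lambda_+/\lambda_-)$. After $O(\log\frac L\epsilon)$ calls, the two solutions are within a factor $e^{2\epsilon}$. Each call makes $O(TJ)=O(\epsilon^{-1}\log^5\frac{nd}\epsilon)$ queries. The vectors $\omega,z,r,X$ stay polynomially bounded, so the calls to $\mathsf{Best}$ obey the bounds stated in Section 2. ∎

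## 5 Robust sub-Gaussian PCA under a monotone norm

Let $M(w)=\sum_iw_iX_iX_i^\top$. A *pass* computes either $M(w)$ or the vector $(X_i^\top YX_i)_i$. We use one concentration result.

**Fact 2** ([JLT20], Appendix A.2, applied with $4\epsilon$). *In the setting of Theorem 3, there is $\gamma=O(\epsilon\log\epsilon^{-1})$ such that the following holds with probability $1-\delta$. Every $w\in\Delta^n$ supported on $G$ with $\|w\|_\infty\le\frac1{(1-4\epsilon)n}$ satisfies*
$$(1-\gamma)\Sigma\preceq M(w)\preceq(1+\gamma)\Sigma.$$

Condition on this event. Let $u=\frac1{(1-\epsilon)n}$, and let $w_G$ be uniform on $G$. Any $w\in\Delta^n$ with $\|w\|_\infty\le(1+\epsilon)u$ puts mass at most $2\epsilon$ outside $G$. Its normalized restriction to $G$ is covered by Fact 2. Hence
$$M(w_G)\preceq(1+\gamma)\Sigma,\qquad M(w)\succeq(1-2\epsilon)(1-\gamma)\Sigma. \tag{6}$$

For $Y\succeq0$, let $\mu(Y)$ be the mean of the $(1-\epsilon)n$ smallest values of $X_i^\top YX_i$. This is the minimum of $\langle M(w),Y\rangle$ over $w\in\Delta^n$ with $\|w\|_\infty\le u$. By (6), $\mu(Y)=(1\pm O(\gamma))\langle\Sigma,Y\rangle$ for all $Y\succeq0$ at once.

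*Proof of Theorem 3.* For $\lambda>0$, apply Theorem 1 to $A_i=X_iX_i^\top\oplus e_ie_i^\top$, with the dual ball
$$\Big\{\tfrac\tau\lambda Y\oplus\mathrm{diag}(y):\ \tau\in[0,1],\ Y\in\mathcal W,\ y\ge0,\ u\|y\|_1=1-\tau\Big\}.$$
The objective is then $\max(N(M(w))/\lambda,\ \|w\|_\infty/u)$, and each query costs one pass. Call $\lambda$ *good* if the returned dual solution has value greater than 1.

Suppose $\lambda$ is good. Averaging the dual constraints over $G$ gives $\frac\tau\lambda\langle M(w_G),Y\rangle+1-\tau>1$. So $\tau>0$, and by (6),
$$\langle\Sigma,Y\rangle\ge\lambda/(1+\gamma). \tag{7}$$

Suppose $\lambda$ is not good. By (1), the returned primal solution has $\|w\|_\infty\le(1+\epsilon)u$ and $N(M(w))\le(1+\epsilon)\lambda$. By (6) and monotonicity of $N$,
$$N(\Sigma)\le(1+O(\gamma))\lambda. \tag{8}$$

The matrix $Y_0$ from Lemma 1 satisfies $\langle\Sigma,Y_0\rangle\le N(\Sigma)\le2d\langle\Sigma,Y_0\rangle$. If $\mu(Y_0)=0$, then $\Sigma=0$ and any output is correct. Otherwise, (8) shows that $\mu(Y_0)/4$ is good, and (7) shows that $4d\,\mu(Y_0)$ is not.

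Bisection in $\log\lambda$ now finds a good $\lambda$ and a value $\lambda'\le(1+\epsilon)\lambda$ that is not good, using $O(\log\frac{\log 2d}\epsilon)$ calls. We output the $Y$ obtained for $\lambda$. Combining (7) at $\lambda$ with (8) at $\lambda'$ completes the proof. ∎

Whenever the output is written as a convex combination of points of $\mathcal W$, the point maximizing $\mu$ enjoys the same guarantee. For the operator norm, an eigendecomposition of $Y$ thus yields a unit vector. For the Ky Fan $k$-norm, it yields a projection of rank at most $k$.

## A Deferred proofs from Section 4

### A.1 Proof of Lemma 3

Write $A_i=CC^\top$, $E=Y'-Y$, and $Y_s=Y+sE$ for $s\in[0,1]$. Fix $s$, and let $R_t=(tI+Y_s)^{-1}$. Differentiating Fact 1 twice gives
$$-\frac{d^2}{ds^2}k_i(Y_s)=\frac{2\sin\pi\alpha}{\pi}\,D,\qquad D:=\int_0^\infty t^\alpha\,\|R_t^{1/2}ER_tC\|_F^2\,dt.$$

As $t$ runs from $0$ to $\infty$, the matrix $tR_t$ moves from $0$ to $I$, with derivative $Y_sR_t^2$. Therefore
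$$\langle A_i,E\rangle=\int_0^\infty\frac{d}{dt}\mathrm{Tr}\big(C^\top(tR_t)E(tR_t)C\big)\,dt=2\int_0^\infty t\,\big\langle Y_sR_t^{3/2}C,\ R_t^{1/2}ER_tC\big\rangle_F\,dt.$$
By Cauchy–Schwarz,
$$\langle A_i,E\rangle^2\le4D\,\Big\langle A_i,\int_0^\infty t^{2-\alpha}Y_s^2R_t^3\,dt\Big\rangle.$$
For a scalar $y>0$, since $\alpha\ge\frac12$,
$$\int_0^\infty\frac{t^{2-\alpha}y^2}{(t+y)^3}\,dt=y^{2-\alpha}\int_0^\infty\frac{t^{2-\alpha}}{(1+t)^3}\,dt\le\frac{y^{2-\alpha}}{\alpha}\le2y^{2-\alpha}.$$
Also $Y_s^{2-\alpha}\preceq eY_s$, because $Y_s\preceq\kappa I$. So $\langle A_i,E\rangle^2\le8eD\,a_i(Y_s)$.

Let $a=a_i(Y)$ and $a'=a_i(Y')$. Using $\frac{\sin\pi\alpha}\pi\ge\frac1{2L}$ and $a_i(Y_s)\le(\sqrt{a'}+\sqrt a)^2$,
$$-\frac{d^2}{ds^2}k_i(Y_s)\ge\frac{(a'-a)^2}{8eL\,a_i(Y_s)}\ge\frac{(\sqrt{a'}-\sqrt a)^2}{8eL}.$$
Integrating against $1-s$ over $[0,1]$, and using $16e\le44$, proves the lemma. ∎

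### A.2 Proof of Lemma 4

We bound each coordinate separately and drop the index $i$. Let $\rho,\rho',\rho''$ be the square roots of $r,r',r''$. Let $u=\sqrt{a'/a}$ and $v=\sqrt{a''/a'}$. The contributions of this coordinate to $h(Q,P)$ and $h(R,Q)$ are
$$h_1=(\rho'-\rho)^2+\rho^2(u-1)^2,\qquad h_2=(\rho''-\rho')^2+\rho'^2(v-1)^2.$$

*The first term.* Assumption 1 gives $|\log u|\le L/2$. It follows that $|\log u|\le L|u-1|$, by considering $u\ge\frac12$ and $u<\frac12$ separately. Hence
$$\rho'|\log u|\le L\big(|\rho'-\rho|+\rho|u-1|\big)\le L\sqrt{2h_1}.$$
The first term is therefore at most
$$2|\log u|\big((\rho''-\rho')^2+2\rho'|\rho''-\rho'|\big)\le Lh_2+4L\sqrt{2h_1h_2}\le4L(h_1+h_2).$$

*The second term.* This term equals $S=(\rho'^2-\rho^2u^2)(v^2-1)$. Let $b=|\rho'-\rho u|$, so that $b\le\sqrt{2h_1}$. There are three cases in which $S$ can be positive.

- If $\rho'\ge\rho u$ and $1\le v\le3$, then $S\le8b\rho'(v-1)\le8\sqrt{2h_1h_2}$.
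- If $\rho'\ge\rho u$ and $v>3$, then $S\le\rho'^2(v^2-1)\le2\rho'^2(v-1)^2\le2h_2$.
- If $\rho'<\rho u$ and $v<1$, then $S\le2b(b+2\rho')(1-v)\le4h_1+4\sqrt{2h_1h_2}$.

In each case $S\le7(h_1+h_2)$. Since $L\ge2$, we have $4L+7\le8L$, and summing over coordinates completes the proof. ∎
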